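# Compatible complex structures on blow-ups of the projective plane

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $\mathcal I_\omega$ be the space of integrable complex structures compatible with a symplectic form $\omega$. Abreu, Granja and Kitchloo [AGK] proved that $\mathcal I_\omega$ is weakly contractible for every symplectic form on an $S^2$-bundle over $S^2$. We study this question on $M_n=\mathbb{CP}^2\# n\overline{\mathbb{CP}}{}^2$.

**Previous results.** The comparison of integrable and almost complex structures was extended to $M_2$ in [ALP], to $M_3$ in [AP], and to certain forms on $M_4$ in [AE]. Anjos, Kędra and Pinsonnault [AKP1] proved it for $n\le4$ on the locus where the exceptional divisors are embedded.

The symplectomorphism group is known for monotone $M_n$ with $n\le5$ [Ev], and for equal blow-ups of total size less than the area of a line [AKP2]. Li, Li and Wu [LLW] computed the symplectic Torelli group when $c_1\cdot[\omega]>0$, except for forms of "type $E$". The first excluded case is the monotone cubic surface. They ask whether the group is finitely generated in type $E$.

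**New results.** We identify homology and cohomology. For $n\ge3$, every symplectic form on $M_n$ is diffeomorphic to one with canonical class $K=-3H+\sum E_i$ whose class is *reduced* (see [KK]):
$$u=\nu H-\sum m_iE_i,\qquad m_1\ge\dots\ge m_n>0,\qquad \nu\ge m_1+m_2+m_3 .$$

**Theorem A.** *Let $n\ge3$ be arbitrary, and let $\omega$ have reduced class with*
$$m_2+\dots+m_n<2\nu. \tag{$*$}$$
*Then $\mathcal I_\omega$ is weakly contractible. In particular, this holds for every symplectic form on $M_n$ with $3\le n\le6$, and for every non-monotone form on $M_7$.*

The last sentence follows from $m_2+m_3+m_4\le\nu$ and $m_5+m_6+m_7\le\nu$. Some hypothesis is necessary:

**Theorem B.** *For some $n$ there is a Kähler form $\omega$ on $M_n$ such that $\mathcal I_\omega$ is not weakly contractible.*

Let $\mathrm{Symp}_h$ and $\mathrm{Diff}_h$ denote the subgroups acting trivially on homology.

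**Corollary C.** *Under $(*)$, $B\mathrm{Symp}_h(M_n,\omega)$ is weakly equivalent to the homotopy quotient by $\mathrm{Diff}_h$ of the space of complex structures with canonical class $K$ for which $u$ is a Kähler class.*

*For the monotone cubic surface, the Hamiltonian group is weakly contractible, and $\pi_0\mathrm{Symp}_h$ is the fundamental group of the moduli space of marked smooth cubic surfaces. In particular it is finitely presented.*

The monotone forms on $M_7$ and $M_8$ are not decided here.

We prove Theorem A by induction on $n$, for pairs consisting of a surface and a configuration of spheres. Varying the symplectic form within its class follows McDuff [M2]. Obtaining transversality from deformation theory follows [AGK].

## 2. Conventions and quoted facts

Let $X$ be a rational 4-manifold with a fixed symplectic canonical class $K$. Let $\mathcal A$ be the space of almost complex structures with canonical class $K$ that are tamed by some symplectic form. Let $\mathcal A_v$ consist of those tamed by a form in the class $v$. All spaces have the $C^\infty$ topology. Tameness is a $C^0$-open condition.

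Write $Y^{\rm int}$ for the set of integrable members of $Y\subset\mathcal A$. Call $Y$ **good** if $Y^{\rm int}\to Y$ is a weak equivalence. The empty set is good.

A *curve* is an irreducible $J$-holomorphic curve. A class is *effective* if it is a sum, possibly empty, of classes of curves. It is *nef* if it is nonnegative on all curves. Put $g(A)=1+(A^2+K\cdot A)/2$, so that
$$g(A+B)=g(A)+g(B)+A\cdot B-1.$$
A *fibre class* $F$ is the class of an embedded sphere of square zero that is symplectic for some form with canonical class $K$.

A *configuration* $D$ is a finite labelled collection of embedded oriented spheres meeting transversally and positively, with no triple points. For $W\subset\mathcal A$, let $W(D)$ consist of those $J\in W$ for which all components of $D$ are holomorphic. Let $Z_C$ consist of those $J$ for which the class $C$ contains an embedded $J$-sphere.

We use the following standard facts.

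**(F1)** Distinct curves intersect positively. A curve $C$ has $g(C)\ge0$, with equality exactly when it is an embedded sphere. By Gromov compactness, a sphere of negative square in the class $C$ depends continuously on $J\in Z_C$. See [MS].

**(F2)** (Taubes [Ta], with wall crossing; see [LL, Zh].) Suppose $A^2-K\cdot A\ge0$, and $(K-A)\cdot v<0$ for some symplectic class $v$ with canonical class $K$. Then $A$ is effective for every $J\in\mathcal A$. The second hypothesis holds if $A\cdot F\ge-1$ for a fibre class $F$: add a large multiple of $F$ to $v$.

**(F3)** Let $C$ be an embedded $J_0$-sphere. If $C^2\ge-1$, the nearby pairs $(J,C')$ form the product of a neighbourhood of $J_0$ and a ball. If $C^2\le-2$, then $Z_C$ is locally the zero set of a $C^1$ map $\psi_C$ to the cokernel of the normal operator, which has real dimension $-2C^2-2$. For distinct spheres these maps are jointly submersive. If $J_0$ is integrable, $d\psi_C$ induces the natural map $H^1(T_X)\to H^1(N_C)$, up to a constant. See [MS] and [AGK, §2].

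**(F4)** (Kuranishi [Ku].) If $J_0\in\mathcal A$ is integrable, then $(X,J_0)$ is a rational surface and $H^2(T_X)=0$. There is a holomorphic family $J_t$ over a ball $B\subset H^1(T_X)$ whose Kodaira–Spencer map is the identity. The map $(\xi,t)\mapsto\exp(\xi)^*J_t$ is a homeomorphism from $\Xi\times B$ onto a neighbourhood of $J_0$ in $\mathcal A^{\rm int}$. Here $\Xi$ is a neighbourhood of $0$ in a complement to the holomorphic vector fields. The smooth statement follows from the Sobolev one by elliptic regularity.

**(F5)** Only finitely many integral classes with $g\ge0$ are orthogonal to some member of a given compact set of classes of positive square. Indeed, the orthogonal complements are uniformly negative definite.

## 3. The tame cone

Zhang [Zh] proved Nakai–Moishezon duality for $n\le9$. We need it for all $n$.

**Proposition 1.** *Let $J\in\mathcal A$ and $v^2>0$. Then $J\in\mathcal A_v$ if and only if $v\cdot C>0$ for every curve $C$.*

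*Proof.* Only "if" needs proof. Fix a Hermitian metric. A positive current has the form $T(\alpha)=\int\alpha(\xi,J\xi)\,d\lambda(\xi)$, where $\lambda$ is a finite measure on the unit sphere bundle. Let $\mu$ be the image of $\lambda$ on $X$. By Sullivan's duality [Su], a class contains a taming form if and only if it is positive on every nonzero closed positive current.

We first prove the following claim. *If $T$ is closed and positive, $C$ is a curve and $T\cdot C<0$, then $T-aC$ is positive for some $a>0$.* Below, $c$ denotes various positive constants.

*Step 1: $\mu(B_r(x))\le cr^2$, uniformly in $x$.* We use a smoothed form of Chirka's function. Choose coordinates at $x$ with $J$ standard at $0$, and put $\varrho=(|z|^2+r^2)^{1/2}$. The standard Levi forms of $\log\varrho$ and $\varrho$ are at least $r^2/(c\varrho^4)$ and $1/(c\varrho)$. Passing to $J$ changes them by $O(1/\varrho)$ and $O(1)$ respectively.

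For a large constant $A$, the $J$-Levi form of $\phi=\log\varrho+A\varrho$ is therefore nonnegative on a fixed ball, and at least $1/(cr^2)$ on $B_r(x)$. Apply $T$ to the exact form $dd^c_J(\chi\phi)$, where $\chi$ is a fixed cutoff.

*Step 2: $\mu(C)>0$.* Let $h:(\Sigma,j)\to X$ be a simple parametrization of $C$. Choose vector fields $V_1,\dots,V_k$ spanning $TX$, and let $\varphi_s$ be the time-one flow of $\sum s_iV_i$. Average the currents of $h_s=\varphi_s\circ h$ against a bump probability density of width $\epsilon$ in $s$. This gives a smooth closed form $\tau_\epsilon$ dual to $C$. The distribution of $\varphi_s(y)$ has density at most $c\epsilon^{-4}$ and is supported in $B_{c\epsilon}(y)$. Its density is at least $\epsilon^{-4}/c$ on $B_{\epsilon/c}(y)$.

For a unit tangent vector $e$ of $\Sigma$, write $dh_s(e)=a+b$ and $dh_s(je)=Ja-Jb$. Then $|b|\le c\epsilon$. The $J$-invariant part of $dh_s(e)\wedge dh_s(je)$ is $a\wedge Ja-b\wedge Jb$. Hence
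$$\tau_\epsilon(\xi,J\xi)=P_\epsilon(\xi)-N_\epsilon(\xi),$$
where $P_\epsilon$ and $N_\epsilon$ are obtained by averaging $|\det_{\mathbb C}(a,\xi)|^2$ and $|\det_{\mathbb C}(b,\xi)|^2$. In particular,
$$\int N_\epsilon\,d\lambda\le c\epsilon^{-2}\int_\Sigma\mu\big(B_{c\epsilon}(h(z))\big)\,dA(z).$$

By Step 1 the right side is bounded, and small discs around the critical points of $h$ contribute at most a constant times their area. Off these discs $h$ is an immersion. By Fubini, the contribution there is at most a constant times the mass of the $c\epsilon$-neighbourhood of $C$. So if $\mu(C)=0$, then $\int N_\epsilon\,d\lambda\to0$ and $T\cdot C\ge0$, a contradiction.

*Step 3: the restriction of $T$ to $C$ is a positive multiple of $C$.* Since $T(\tau_\epsilon)$ is constant, $\int P_\epsilon\,d\lambda$ is bounded. Near a smooth point of $C$, write $C=\{y=0\}$ with $y$ a submersion to $\mathbb R^2$.

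Suppose $|y(x)|\le\epsilon/c$. The points $z$ with $h(z)$ within distance of order $\epsilon$ from $x$ fill an area comparable to $\epsilon^2$. At these points $|a|$ is bounded below, and the complex line of $a$ is within $O(\epsilon)$ of $\ker dy$. Thus at $x$,
$$P_\epsilon(\xi)\ge c^{-1}\epsilon^{-2}\big(|dy(\xi)|^2+|dy(J\xi)|^2\big)-c .$$
It follows that, locally,
$$\int_{|y|\le\delta}\big(|dy(\xi)|^2+|dy(J\xi)|^2\big)\,d\lambda=O(\delta^2).$$
In particular, almost every $\xi$ over the smooth part of $C$ is tangent to $C$.

Let $\chi_\delta$ be a cutoff at scale $|y|\le\delta$, equal to $1$ near $C$. For a 1-form $\beta$ supported in the chart, Cauchy–Schwarz gives
$$|T(\chi_\delta\, d\beta)|=|T(d\chi_\delta\wedge\beta)|\le c\,\mu(0<|y|\le\delta)^{1/2}\to0 .$$
So $1_CT$ is closed along the connected smooth part of $C$, and is a constant multiple of $C$ there. The singular points carry no mass, by Step 1. The multiple is positive, by Step 2. This proves the claim.

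*Conclusion.* By (F2), every rational class in the forward cone has an effective positive multiple. Thus $v$ lies in the forward cone. Suppose $v$ is not tame, and let $v'$ be the first non-tame class on a segment from a tame class to $v$. Then $v'$ is positive on curves, nonnegative on all closed positive currents, and zero on one such current $T\ne0$.

If $T\cdot C<0$ for some curve $C$, the claim gives a closed positive current $T-aC$ on which $v'$ is negative. Hence $T$ is nonnegative on all curves, and therefore on the forward cone. It vanishes at the interior point $v'$, so $[T]=0$. This contradicts the tameness of $J$. ∎

## 4. Four comparison lemmas

Let $\mathcal S_v$ be the space of symplectic forms with class $v$ and canonical class $K$.

**Lemma 2.** *$\mathcal A_v$ is good if and only if $\mathcal I_\omega$ is weakly contractible for all $\omega\in\mathcal S_v$.*

*Proof.* Let $P$ be the space of tame pairs $(\omega,J)$ with $\omega\in\mathcal S_v$, and let $P'\subset P$ consist of the Kähler pairs. The projection $P\to\mathcal S_v$ is a bundle with contractible fibres.

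The projections $P\to\mathcal A_v$ and $P'\to\mathcal A_v^{\rm int}$ have nonempty convex fibres and local sections. For $P'$ this uses two facts. Tame classes of a complex surface with $b^+=1$ are Kähler [LZ]. Kähler forms persist under deformation (Kodaira–Spencer), and their class can be kept fixed because $h^{2,0}=0$. By partitions of unity, both projections are homotopy equivalences.

Thus $\mathcal A_v$ is good exactly when $P'\to\mathcal S_v$ is a weak equivalence. By Moser's theorem this map is locally trivial with fibres $\mathcal I_\omega$. ∎

**Lemma 3 (fixing data).** *Let a group $G$ of diffeomorphisms preserve $Y$, and let $q:Y\to B$ be continuous and equivariant. Suppose the orbits in $B$ are open and the orbit maps have local sections. Then $Y$ is good if and only if all fibres of $q$ are good.*

*Proof.* The local sections trivialize both $q$ and $q|_{Y^{\rm int}}$. Compare the homotopy sequences. ∎

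By isotopy extension, this applies when $q(J)$ is a configuration extending a fixed configuration $D$.

**Lemma 4 (removing a stratum).** *Let $W\subset\mathcal A$ be open and $\mathrm{Diff}_0$-invariant, and let the fibre class $F$ be nef throughout $W$. Let $D$ be a configuration. Let $C$ be a class with $C^2\le-3$ that is not the class of a component of $D$. Put $Z=W(D)\cap Z_C$. Assume that:*

- *$Z$ is closed in $W(D)$;*
- *for $J\in Z$, the union $\Delta$ of $D$ and the sphere in the class $C$ is a configuration with $\Delta\cdot F\le3$.*

*If $W(D)$ and $Z$ are good, then $W(D)\setminus Z$ is good.*

*Proof.* By Lemma 3 we may let $D$ move. So replace $W(D)$ by the space $Y$ of pairs $(J,D')$ with $D'$ isotopic to $D$ and $J\in W(D')$. Replace $Z$ in the same way.

Let $J_0\in Z$ be integrable. The system $|F|$ is a ruling. On a general fibre, $\Omega^1(\log\Delta)\otimes K$ is an extension of $\mathcal O(\Delta\cdot F-4)$ by $\mathcal O(-2)$. It therefore has no global sections, and $H^2(T_X(-\log\Delta))=0$ by Serre duality. The sequence
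$$0\to T_X(-\log\Delta)\to T_X\to\bigoplus_i N_{\Delta_i}\to0$$
shows that $H^1(T_X)\to\bigoplus_i H^1(N_{\Delta_i})$ is onto. Thus the maps $\psi$ of (F3) remain jointly submersive on the Kuranishi ball.

By (F3) and (F4), both $(Y,Z)$ and $(Y^{\rm int},Z^{\rm int})$ are locally of the form $(V\times\mathbb R^c,V\times0)$. Here $V$ is open in a Fréchet space and $c=-2C^2-2\ge4$. In both pairs the normal coordinate is $\psi_C$.

Removing $Z$ or $Z^{\rm int}$ therefore changes neither $\pi_0$ nor $\pi_1$. For a local system $L$ on $Y$, the Thom isomorphism
$$H^*(Y,Y\setminus Z;L)\cong H^{*-c}(Z;L\otimes\mathrm{or})$$
restricts to the corresponding isomorphism for the integrable pair. By the five lemma, $(Y\setminus Z)^{\rm int}\to Y\setminus Z$ is an isomorphism on cohomology with all local coefficients. It is also an isomorphism on $\pi_0$ and $\pi_1$, so it is a weak equivalence. ∎

We next consider blowing up a point $p\in X$, using an integrable germ at $p$ for which $D$ is holomorphic. The total transform $\widetilde D$ contains a $(-1)$-sphere $E$ meeting the rest of $\widetilde D$ in at most two points. Conversely, such a sphere can be blown down using an integrable germ along it. Fix $w>0$ and put
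$$Y=\mathcal A_v(D),\qquad \widetilde Y=\bigcup_{0<\epsilon\le w}\mathcal A_{v-\epsilon E}(\widetilde D).$$

**Lemma 5 (blowing up and down).** *$\widetilde Y$ is good if $Y$ is good for every choice of blow-down. $Y$ is good if $\widetilde Y$ is good for every choice of blow-up at $p$. The same holds for $\mathcal A(D)$ and $\mathcal A(\widetilde D)$.*

*Proof.* Let $Q$ be $p$ or $E$, and let $\mathcal Y$ be the corresponding space. We first normalize families near $Q$.

Let $J_s\in\mathcal Y$ be a family over a closed ball $P$, integrable over a subpolyhedron $P_0$. Suppose it equals a fixed integrable germ near $Q$ over a subpolyhedron $P_1$ that is empty or contractible. We claim that the family can be deformed rel $P_1$, staying integrable over $P_0$, until it equals one integrable germ near $Q$ for all $s$.

Use as a model $(\mathbb C^2,0)$, or its blow-up along the exceptional curve. Coordinate axes model the branches of the configuration that meet $Q$. A *chart* for $J_s$ is a smooth identification of germs with the model, respecting the branches, whose derivative is complex linear along $Q$. We choose a continuous family of charts, constant over $P_1$, in three stages.

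1. Choose the linear parts. For $Q=p$ these are adapted complex frames. For $Q=E$, first extend the holomorphic structures on $N_E$ from $P_0\cup P_1$ to $P$; the choices form affine spaces. The linear parts are then isomorphisms of $(E,N_E)$ with $(\mathbb P^1,\mathcal O(-1))$ respecting the at most two marked points. In both cases they form a principal bundle over $P$. It has a section extending the constant one over $P_1$.

2. Over $P_0$ choose holomorphic charts with these linear parts. They exist locally in $s$, by (F4) and simultaneous contraction of $(-1)$-curves in holomorphic families [FN]. Such a chart amounts to two holomorphic functions that vanish on $Q$ and on the prescribed branches, and have prescribed normal derivatives. These conditions are convex. So the local choices patch by a partition of unity in $s$, relative to $P_0\cap P_1$.

3. Extend to smooth charts over $P$. This is possible because adapted complex splittings of the normal sequence form an affine space, and adapted tubular neighbourhoods with given derivative form a contractible space.

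By isotopy extension, a family of diffeomorphisms preserving the configuration makes these charts constant. This family is null-homotopic rel $P_1$. After pulling back by it, $J_s$ equals a fixed integrable $J_0$ on $TX|_Q$ for all $s$. It equals $J_0$ near $Q$ for $s\in P_0\cup P_1$.

Near $Q$, write $J_s$ as the graph of an antilinear tensor relative to $J_0$, and cut this tensor off in a small neighbourhood of $Q$. This homotopy preserves the configuration and is stationary over $P_0\cup P_1$. It is $C^0$-small, so it stays in $\mathcal Y$. The claim follows.

Let $\mathcal Y[J_0]$ consist of the structures with germ $J_0$, where compact families are required to agree with $J_0$ on a common neighbourhood. Apply the claim to maps $(B^k,S^{k-1})\to(\mathcal Y,\mathcal Y^{\rm int})$, with $P_1$ empty. Apply it also to their null-homotopies, with $P_0$ and $P_1$ the two hemispheres of $\partial B^{k+1}$. We find that $\mathcal Y$ is good if and only if every $\mathcal Y[J_0]$ is good.

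It remains to see that blowing up identifies $Y[J_0]$ with $\widetilde Y[\widetilde J_0]$. If $v$ tames $J$, the usual blow-up construction shows that $v-\epsilon E$ tames $\widetilde J$ for small $\epsilon$. Conversely, a nonzero closed positive current $T$ for $J$ pulls back to one for $\widetilde J$, using a local potential near $p$. If $v-\epsilon E$ is tame, then $v\cdot T=(v-\epsilon E)\cdot\pi^*T>0$. So $v$ is tame by Sullivan's duality. ∎

## 5. Rulings

Call a class *vertical* if it is orthogonal to the fibre class $F$. Call a curve $\sigma$ a *section* if $\sigma\cdot F=1$.

**Lemma 6.** *Suppose $F$ is nef. Every nonzero effective vertical class $A$ has $g(A)\le0$. If $g(A)=0$, then $\sigma\cdot A\le1$ for every section $\sigma$. In particular, vertical curves are embedded spheres, and each has intersection number at most one with any other vertical curve or section.*

*Proof.* If $g(A)\ge1$, then $-A$ is effective by (F2), contradicting tameness. If $g(A)=0$, then $F-A$ is effective by (F2). Its components are vertical, so $\sigma\cdot(F-A)\ge0$. For the last sentence, take $A$ to be one vertical curve or the sum of two. ∎

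**Lemma 7.** *Let $X$ be an $S^2$-bundle over $S^2$, and let $W$ be the open set of $J\in\mathcal A$ for which $F$ is nef. Let $D$ be a configuration consisting of spheres in the class $F$ and one or two sections, the sections meeting at most once. Then $W(D)$ is good.*

*Proof.* For $J\in W$ the class $F$ cannot split, since $F^\perp=\mathbb ZF$. The $J$-spheres in the class $F$ therefore form a smooth fibration depending continuously on $J$ [Gr, MS].

Suppose first that the sections are disjoint. By Lemma 3, fix the fibration and the complex structures on its fibres. The required local sections come from parallel transport along a connection tangent to the sections, and from uniformization with parameters.

What remains is the space of all orientation-compatible almost complex structures that induce the given vertical structure and preserve the sections. All of them are tamed, by Thurston's construction. Such a structure consists of a complex structure on the horizontal quotient and an off-diagonal term vanishing along the sections. So the space is contractible.

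Its integrable members are given by a complex structure on the base and a holomorphic structure on a fixed smooth principal bundle, whose group is the affine group or $\mathbb C^*$. On a curve, such holomorphic structures form an affine space. So the integrable subspace is contractible too.

Now suppose the sections meet at $p$. By Lemma 3 we may add to $D$ the fibre through a fixed general point of one section. Then $W(D)=\mathcal A(D)$. Blow up $p$.

For every $J\in\mathcal A(\widetilde D)$, the class $F$ is nef and $F-E$ is effective. Some component of $F-E$ meets $E$ positively. By Lemma 6 it has genus zero and meets $E$ once, so its class is $F-E$. It is disjoint from the other components of $\widetilde D$. Fix it by Lemma 3 and blow it down. The sections are now disjoint, so the first case and Lemma 5 finish the proof. ∎

## 6. Classes of nonpositive area

Assume $(*)$, and call $u\cdot C$ the *area* of $C$. Put $F=H-E_1$ and $f=u\cdot F$. Then
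$$m_2+m_3\le f,\qquad u\cdot(K+F)<0 .$$
Let $e_2$ be whichever of $E_2$ and $F-E_2$ has smaller area, and put $e_i=E_i$ for $i\ge3$. The areas $w_i=u\cdot e_i$ satisfy
$$f/2\ge w_2\ge\dots\ge w_n>0 .$$
For $C=kE_1+dF-\sum_{i\ge2}a_iE_i$ we have $C\cdot F=k$ and
$$2g(C)=(k-1)(2d-k-2)-\sum a_i(a_i-1). \tag{1}$$
If $k=1$ and $g(C)\ge0$, then every $a_i$ is $0$ or $1$, and $g(C)=0$. We call these *section classes*.

**Lemma 8.**

1. *If $g(C)\ge0$ and $C\cdot F\ge2$, then $u\cdot C>0$.*
2. *If $g(C)\ge0$ and $C\cdot F<0$, then $u\cdot C\le0$.*
3. *A section class of square at least $-2$, $-1$, $0$ has area at least $0$, $w_2$, $f$ respectively.*
4. *Let $\sigma_1,\sigma_2$ be section classes of nonpositive area with $\sigma_1\cdot\sigma_2\ge0$. Let $R$ be the sum of those classes $e_i$ and $F-e_i$ that are orthogonal to both. Then*
$$\sigma_1\cdot\sigma_2=0,\qquad R=K+2F+\sigma_1+\sigma_2,\qquad u\cdot R<f. \tag{2}$$
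5. *No three section classes of nonpositive area have pairwise nonnegative products.*

*Proof.* (1) The class $K+F+C$ is effective by (F2). Hence $u\cdot C\ge-u\cdot(K+F)>0$.

(2) Replacing a positive $a_i$ by zero decreases neither genus nor area. So assume $b_i=-a_i\ge0$, and put $l=-k\ge1$ and $t=-d$. By formula (1),
$$\sum b_i(b_i+1)\le(l+1)(2t+2-l).$$
Thus $t\ge0$. The right side is at most $(t+1)(t+2)$, so $b_i\le t+1$.

If $\sum b_i\le2t+1$, then
$$\sum b_im_i\le(t+1)m_2+tm_3\le m_1+tf,$$
which gives $u\cdot C\le0$. Otherwise $K\cdot C=l+2t-\sum b_i\le l-2$. Then $A=K+F-C$ has $A\cdot F\ge-1$ and
$$A^2-K\cdot A=C^2-K\cdot C+2l-2\ge2l-4-2K\cdot C\ge0 .$$
So $A$ is effective, and $u\cdot C\le u\cdot(K+F)<0$.

(3) Write $\sigma=E_1+dF-\sum_{i\in I}E_i$. If $\sigma^2\ge-2$, then $|I|\le2d+1$. Hence $\sum_Im_i\le m_1+df$, and $u\cdot\sigma\ge0$. If $\sigma^2\ge-1$, apply this after subtracting whichever of $e_2$, $F-e_2$ is orthogonal to $\sigma$. If $\sigma^2\ge0$, apply it to $\sigma-F$.

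(4) Expanding in the basis gives
$$K+F+\sigma_1+\sigma_2=(\sigma_1\cdot\sigma_2-1)F+R.$$
The left side has negative area, and all three assertions follow.

(5) Let $\sigma_1,\sigma_2,\sigma_3$ be such classes. They are pairwise orthogonal by (4). Form $R$ from $\sigma_1$ and $\sigma_2$. Add to $\sigma_3$ every term of $R$ that has product $1$ with $\sigma_3$. The result is a section class $\tau$ orthogonal to $\sigma_1$, $\sigma_2$ and $R$, of area at most $u\cdot R<f$. Pairing the identity in (2) with $\tau$ gives $K\cdot\tau=-2$, so $\tau^2=0$. This contradicts (3). ∎

For $1\le j\le n$, let $\Lambda_j$ be the orthogonal complement of $e_{j+1},\dots,e_n$. Let $u_j$ be the projection of $u$ to $\Lambda_j\otimes\mathbb R$. Let $X_j$ be the manifold obtained by blowing down spheres in the classes $e_n,\dots,e_{j+1}$. Thus $H_2(X_j)=\Lambda_j$, $X_n=M_n$, and $X_1$ is an $S^2$-bundle with fibre class $F$.

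Projection does not decrease $g$. So Lemma 8(2) shows that $F$ is nef for every structure on $X_j$ tamed by $u_j$, or by $u_{j-1}-\epsilon e_j$ with $0<\epsilon\le w_j$.

**Definition.** A finite family of classes $C_a\in\Lambda_j$ is *admissible at level $j$* if there are *index sets* $I_a\subset\{j+1,\dots,n\}$ such that the *lifts* $\widehat C_a=C_a-\sum_{i\in I_a}e_i$ satisfy
$$u\cdot\widehat C_a\le0,\qquad \widehat C_a\cdot\widehat C_b\ge0\quad(a\ne b).$$
A configuration in $X_j$ is admissible if the classes of its components are.

**Lemma 9.** *Let $j\ge2$. Let $J$ be a tamed structure with $F$ nef, either on $X_{j-1}$, or on $X_j$ with an embedded sphere $E$ in the class $e_j$. Let $C_a$ be distinct curves, different from $E$, whose projections $C'_a\in\Lambda_{j-1}$ are admissible at level $j-1$. Then:*

1. *All $C_a$ are embedded spheres. At most two are sections, and the others are vertical.*
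2. *$C'_a\cdot C'_b\le1$ for $a\ne b$. For two sections this product equals $|I_a\cap I_b|$.*
3. *If three of the projections have pairwise products $1$, then each of their index sets has at least two elements, and no index belongs to all three.*

*Proof.* Statement (1) follows from Lemma 6 and Lemma 8(1),(5).

By Lemma 6, each projection is $C_a$ or $C_a+E$, and is effective of genus zero. Apply Lemma 6 to sums of one, two or three vertical projections. This proves (2) when one of the two curves is vertical. It also shows that a triple as in (3) contains at most one vertical curve.

For two sections $C_1,C_2$, the lifts are orthogonal by Lemma 8(4). Hence $C_1'\cdot C_2'=|I_1\cap I_2|$. Form $R$ from the two lifts. Each common index $i$ contributes a term $F-e_i$ to $R$, of area at least $f/2$. Since $u\cdot R<f$, there is at most one common index. This proves (2).

A triple as in (3) consists of two sections $C_1,C_2$, with a common index $i_0\ge j$, and a vertical curve $C_3$. The formula for $R$ gives
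$$R\cdot C_3'=K\cdot C_3'+2=-(C_3')^2 .$$
If this is nonzero, $R$ has a term of index less than $j$, and its area is at least $w_{i_0}$. Together with $F-e_{i_0}$, this contradicts $u\cdot R<f$. Thus $(C_3')^2=0$, so $C_3'=F$. Its lift has nonpositive area, so $\sum_{i\in I_3}w_i\ge f$.

The lifts have nonnegative products, so $|I_3\cap I_a|\le1$ for $a=1,2$. Suppose $I_3$ meets $I_1\cup I_2$ in at most one index. Then its other indices contribute terms $e_i$ to $R$ of total area at least $f/2$. Together with $F-e_{i_0}$, this is again impossible. Hence $I_3$ meets $I_1$ and $I_2$ in two different indices, and neither is $i_0$. This proves (3). ∎

## 7. Proof of Theorem A

By Lemma 2, Theorem A is the case $j=n$, $D=\emptyset$ of the following statement.

**Proposition 10.** *For every admissible configuration $D\subset X_j$, the space $\mathcal A_{u_j}(D)$ is good.*

### The case $j=1$

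Assume the space is nonempty. By Lemma 9, $D$ consists of fibres and at most two sections, and the sections meet at most once.

Suppose $D$ has no section. The space $\mathcal A_{u_1}$ is good by [AGK] and Lemma 2. Apply Lemma 3 repeatedly to the fibre through a chosen point. This shows that $\mathcal A_{u_1}(D)$ is good.

Now let $D$ contain a section $\sigma$, and take $W$ as in Lemma 7. By Proposition 1, $\mathcal A_{u_1}(D)$ is obtained from the good space $W(D)$ by removing those $J$ that have a curve $C$ of nonpositive area. If there are none, we are done.

Otherwise, adding $C$ with empty index set preserves admissibility. So $C$ is a section, $C\cdot\sigma=0$, and $D$ has no other section. This determines the class $C$. The removed set is therefore $W(D)\cap Z_C$. It is closed, and it is good by Lemmas 3 and 7. If $C^2\le-3$, Lemma 4 applies.

By Lemma 8(3), the only remaining case is $C^2=-2$ and $u\cdot C=0$. Then $X_1=S^2\times S^2$ has factors of equal area, and $\sigma$ has the diagonal class. Every $J\in\mathcal A_{u_1}(D)$ has two transverse rulings [Gr]. They identify $(X_1,\sigma)$ with $\sigma\times\sigma$ and its diagonal.

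Fix both rulings by Lemma 3. What remains is the contractible space of pairs of oriented complex structures on the two tangent distributions that agree along the diagonal. All of these are tamed by the product form. The integrable ones are the products of a complex structure on $\sigma$ with itself, and these also form a contractible space.

### The inductive step

Let $j\ge2$, and write $e=e_j$ and $w=w_j$.

**Minimal classes.** Consider classes in $\Lambda_j$ of genus zero, $F$-degree $0$ or $1$, and square at least $-1$. The vertical ones are $F$, $e_i$ and $F-e_i$ with $i\le j$. By this and Lemma 8(3), every such class has area at least $w$, and equality forces square $-1$. Let $\mathcal L$ be the finite set of such classes that lie in $\Lambda_{j-1}$ and have area $w$.

For $J\in\mathcal A_{u_j}$, every class in $\mathcal L\cup\{e\}$ contains an embedded $J$-sphere. This is Pinsonnault's argument [Pi]. The class is effective by (F2). Its components have $F$-degree $0$ or $1$, and hence genus zero. One of them has negative $K$-degree, so it has square at least $-1$ and area at least $w$. It is therefore the only component. The same argument applies to $\mathcal L$ for $J\in\mathcal A_{u_{j-1}}$ on $X_{j-1}$.

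Put
$$U=\bigcup_{0<\epsilon\le w}\mathcal A_{u_{j-1}-\epsilon e},$$
and let $W\subset U$ be the open subset where all classes in $\mathcal L\cup\{e\}$ contain embedded spheres. Then $\mathcal A_{u_j}\subset W$. For $J\in W$, let $E$ be the sphere in the class $e$. The class $u_{j-1}$ vanishes on $E$ and is positive on every other curve.

**Step 1: $W(D)$ is good for every admissible $D$.**

Let $J\in W(D)$. A component of $D$ other than $E$ has $F$-degree at most one, so it meets $E$ at most once. The projections of these components are admissible at level $j-1$, with the same lifts. The index $j$ is added exactly for those components that meet $E$.

Consider also the spheres in the classes $L\in\mathcal L$ that are not in $D$, and give each the index set $\{j\}$. The lift $L-e$ has area zero. Its product with any other lift is at least the product of the projections minus one. So among all these curves, any subfamily whose projections have pairwise positive products is admissible at level $j-1$.

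By Lemma 9, all products of projections of distinct curves are at most one. Moreover, three curves with pairwise products one must all belong to $D$, and cannot all meet $E$. Since
$$C_a'\cdot C_b'=C_a\cdot C_b+(C_a\cdot E)(C_b\cdot E),$$
the union $D^+$ of $D$, $E$ and the $\mathcal L$-spheres is a configuration. In it, $E$ meets the other components in at most two points.

By Lemma 3, it suffices to show that $U(D^+)$ is good for each fixed $D^+$. Blow down $E$. The components of $D$ other than $E$ become an admissible configuration $D'\subset X_{j-1}$. By induction, $\mathcal A_{u_{j-1}}(D')$ is good.

For every structure in this last space, the $\mathcal L$-spheres exist. By the same application of Lemma 9, they form a configuration together with $D'$. So the subspaces obtained by fixing them are good, by Lemma 3. Lemma 5 now shows that $U(D^+)$ is good.

**Step 2: the curves to be removed.**

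By Proposition 1, $J\in W$ lies in $\mathcal A_{u_j}$ exactly when it has no curve $C$ of nonpositive area. Such a curve has $F$-degree at most one, so it is an embedded sphere. It meets $E$, because $u_{j-1}\cdot C>0$. Thus $C\cdot E=1$, and $C'=C+e$ has area in $(0,w]$.

If $C^2\ge-2$, then $C'\in\mathcal L$. In that case $C$ and $C'$ are distinct curves with $C\cdot C'=-1$, which is impossible. Hence $C^2\le-3$.

By (F5), only finitely many such classes occur as $J$ ranges over $W$. List them as $C_1,\dots,C_r$ in order of nondecreasing area, and put
$$W_k=W\setminus(Z_{C_1}\cup\dots\cup Z_{C_k}).$$
Then $W_0=W$ and $W_r=\mathcal A_{u_j}$.

We check that $Z_{C_k}\cap W_{k-1}$ is closed in $W_{k-1}$. At a limit point, $C_k$ is effective by Gromov compactness. Some component $C$ meets $E$ positively, and
$$u_{j-1}\cdot C\le u_{j-1}\cdot C_k\le w.$$
So $C$ has nonpositive area, and $C=C_i$ for some $i\ge k$. The ordering forces equality in the first inequality, so all other components equal $E$. Since $C\cdot e=C_k\cdot e=1$, we get $C=C_k$. In particular, each $W_k$ is open.

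**Step 3: $W_k(D)$ is good for every admissible $D$.**

We use induction on $k$, for all $D$ at once. Step 1 is the case $k=0$. If $D$ has a component in the class $C_k$, then $W_k(D)$ is empty. Assume it has none.

For $J\in W_{k-1}(D)\cap Z_{C_k}$, let $C$ be the sphere in the class $C_k$. The classes of $D\cup C$ are admissible at level $j$, with $C$ as its own lift. At level $j-1$ the index set of $C$ is $\{j\}$. As in Step 1, Lemma 9 shows that $D\cup C$ is a configuration, and its $F$-degree is at most two.

By induction on $k$, each $W_{k-1}(D\cup C)$ is good. By Lemma 3, $W_{k-1}(D)\cap Z_{C_k}$ is good. Lemma 4 then shows that $W_k(D)$ is good.

Taking $k=r$ proves Proposition 10, and hence Theorem A. ∎

### Proof of Corollary C

The group $\mathrm{Diff}_h$ acts transitively on $\mathcal S_u$ [M1, KK], so the homotopy quotient of $\mathcal S_u$ is $B\mathrm{Symp}_h$. The maps in Lemma 2 are equivariant weak equivalences. This proves the first assertion.

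Take $n=6$ and $u=-K$. Then $\mathcal A_u^{\rm int}$ consists of marked smooth cubic surfaces. An automorphism that is trivial on homology descends to a projective transformation fixing six points in general position, so it is the identity. Thus $\mathrm{Diff}_h$ acts freely.

By (F4), the quotient map is a principal bundle over the variety $\mathcal M$ of six ordered points in general position modulo $PGL_3$. Hence $B\mathrm{Symp}_h\simeq\mathcal M$. The variety $\mathcal M$ is a finite orbifold cover of the moduli space of smooth cubic surfaces, whose orbifold universal cover is contractible [Al]. So $\mathcal M$ is aspherical, and the second assertion follows. ∎

## 8. Proof of Theorem B

We use a symplectic line arrangement that violates Pappus's theorem, as in Ruberman–Starkston [RS].

**The arrangement.** Take a general Pappus arrangement of nine lines with nine triple points. Near one triple point, translate one line slightly, cutting off the translation in an annulus that meets no other line. Perturb the complex structure near this annulus to keep the line holomorphic.

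This gives nine holomorphic spheres for a tame structure that is integrable near all their intersections. Only eight triple points remain. By Pappus's theorem, no complex line arrangement has exactly these incidences.

Fix a large integer $N$. Blow up all intersection points, and further points on each line, until the disjoint proper transforms $C_1,\dots,C_9$ have square $-N$. The number of blow-ups is $n\le9(N+1)$. The resulting structure $J_*$ is tamed by a class $v=H-\sum\epsilon_pE_p$ with $0<\epsilon_p<1/N$. We may assume that $1$ and the $\epsilon_p$ are rationally independent.

**The classes.** For $S\subset\{1,\dots,9\}$ and small $\delta>0$, put
$$v_0=v+\sum_i\frac{v\cdot C_i}{N}\,C_i,\qquad v_S=v_0-\delta\sum_{i\notin S}C_i .$$
Each of these classes has the form $\nu H-\sum m_pE_p$ with $\nu>1$ and $0<m_p<4/N$. For large $N$ we have $\sum m_p^2<1/6$.

Each $v_S$ is a Kähler class. Indeed, blow up $n$ distinct points of a smooth curve of degree $d=\lceil\sqrt n\,\rceil$. For every subset $P$ of the points, $dH-\sum_{p\in P}E_p$ is nef. Since $4d/N<1$, the class $v_S$ is a positive multiple of $H$ plus a nonnegative combination of these classes. It is also positive on each $E_p$, so the Nakai–Moishezon criterion applies.

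By the choice of $v$, every integral class orthogonal to $v_0$ has the form $\sum a_iC_i$. The $a_i$ are integers, because each line contains a blown-up point lying on no other line. The inequality $g\ge0$ reads
$$\sum_i\big(-Na_i^2+(N-2)a_i\big)\ge-2 .$$
Its only nonzero solutions are the classes $C_i$. By (F5), for small $\delta$ every other nonzero class with $g\ge0$ has the same nonzero sign on all the $v_S$. Proposition 1 gives
$$\mathcal A_{v_S}=\mathcal A_{v_\emptyset}\setminus\bigcup_{i\in S}Z_{C_i}. \tag{3}$$

Put $Z=\mathcal A_{v_\emptyset}\cap\bigcap_iZ_{C_i}$. By (3) and (F3), it is a closed submanifold of $\mathcal A_{v_\emptyset}$ of finite codimension $c$. The class $v_\emptyset$ is positive on the $C_i$, and equals $v$ plus a positive combination of them. So $J_*\in Z$ by Proposition 1.

**$Z$ has no integrable point.** Suppose $J\in Z$ is integrable. If a curve has class $-tH+\sum b_pE_p$ with $t\ge1$, adjunction gives
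$$\sum b_p(b_p+1)\le(t+1)(t+2)\le6t^2 .$$
By Cauchy–Schwarz, applied to the positive $b_p$, we get $\sum b_pm_p<t$. The curve would then have negative $v_\emptyset$-area. So $H$ is nef.

Since $H^2=1$ and $K\cdot H=-3$, the system $|H|$ defines a birational morphism to $\mathbb P^2$. Its total exceptional classes are the $E_p$. The $C_i$ are proper transforms of nine distinct lines, and $C_i\cdot E_p$ is the multiplicity of the $i$-th line at the corresponding point. Distinct lines share no infinitely near point. So these lines have exactly the forbidden incidences, a contradiction.

**Conclusion.** Suppose every $\mathcal A_{v_S}$ is good. By (3), those with $S\ne\emptyset$ form a finite open cover of $\mathcal A_{v_\emptyset}\setminus Z$ that is closed under intersections. Weak equivalences glue over such covers, so $\mathcal A_{v_\emptyset}\setminus Z$ is good.

This space has the same integrable points as $\mathcal A_{v_\emptyset}$, so its inclusion into $\mathcal A_{v_\emptyset}$ is a weak equivalence. But the Thom isomorphism gives
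$$H^c(\mathcal A_{v_\emptyset},\mathcal A_{v_\emptyset}\setminus Z;\mathbb Z/2)\cong H^0(Z;\mathbb Z/2)\ne0 .$$

Hence some $\mathcal A_{v_S}$ is not good. By Lemma 2, some form $\omega$ in the class $v_S$ has $\mathcal I_\omega$ not weakly contractible. Cohomologous symplectic forms on $M_n$ are diffeomorphic [M1], so $\omega$ is a Kähler form. ∎
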